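# Sums of powers: the maximal rank up to a constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge4$ the largest Waring rank of a complex form of degree $d$ exceeds the rank of the general form by at most a constant, which does not depend on the number of variables. The best general bound known before was essentially twice the generic rank. The proof diagonalizes a pencil of Hessians and then assembles a power sum presentation from small blocks of variables.

- 0\. Introduction
- 1\. Subspaces in general position
- 2\. Pencils of Hessians
- 3\. Blocks of variables and presentations of zero
- 4\. Tangent spaces for several blocks
- 5\. A triangular system of equations
- 6\. Proof of the main result
- References

## 0. Introduction

**0.1** The *rank* $\operatorname{rk}f$ of a complex form $f$ of degree $d$ in $n$ variables is the least $r$ with $f=l_1^d+\dots+l_r^d$ for linear forms $l_i$. We write $r_{\rm gen}(n,d)$ for the rank of the general form and $r_{\max}(n,d)$ for the largest rank that occurs. Counting parameters gives
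$$r_{\max}(n,d)\ \ge\ r_{\rm gen}(n,d)\ \ge\ \gamma(n):=\frac1n\binom{n+d-1}{d}=\frac{(n+1)\cdots(n+d-1)}{d!}.$$
The generic rank is known.

**0.2 Theorem** [Alexander, Hirschowitz 1995]. *For $d\ge3$ one has $r_{\rm gen}(n,d)=\lceil\gamma(n)\rceil$, except for $(n,d)=(3,4),(4,4),(5,4),(5,3)$, where it is larger by one.*

**0.3** The corresponding problem for $r_{\max}$ is posed in [Ranestad, Schreyer 2000, 0.3]. Rank is not semicontinuous, and special forms may need more summands than the general one, cf. [Buczyński, Teitler 2015].

The upper bounds of [Białynicki-Birula, Schinzel 2008], [Jelisiejew 2014] and [Ballico, De Paris 2013] are asymptotic to $d\,\gamma(n)$ for fixed $d$. The bound $r_{\max}\le2r_{\rm gen}$ is due to [Blekherman, Teitler 2015], and was lowered to $2r_{\rm gen}-1$ in [Buczyński, Han, Mella, Teitler 2018]. This leaves a gap of order $n^{d-1}$.

Two neighbouring problems have seen recent progress. By [Buczyński, Michałek 2026], the maximal rank of $n\times n\times n$ tensors is $n^2/3+O(n^{3/2})$. By [Brosch, Shapiro 2026], maximal and generic rank agree for sums of powers of forms of sufficiently high degree. For powers of linear forms we prove:

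**0.4 Theorem.** *For every $d\ge4$ there is a constant $C_d$ such that every complex form of degree $d$, in any number $n$ of variables, is a sum of at most*
$$\frac1n\binom{n+d-1}{d}+C_d$$
*powers of linear forms. In particular $0\le r_{\max}(n,d)-r_{\rm gen}(n,d)\le C_d$ for all $n$.*

For instance, the maximal rank of quartics is $(n+1)(n+2)(n+3)/24+O(1)$. Binary forms show that the constant has to depend on $d$. We do not compute $C_d$, and our proof does not cover cubics.

**Questions:** Does the theorem hold for $d=3$? Is $r_{\max}(n,d)=r_{\rm gen}(n,d)$ for $n\gg d$?

**0.5** The two recent papers above construct a presentation of zero at which the sum map is a submersion. For our problem such a presentation needs at least $\gamma(n)+n$ summands, since its $GL_n$-orbit has dimension $n^2$ and lies in the zero fibre. A bounded error therefore requires coordinates adapted to the given form.

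In section 2 we show that $f$ either has a derivative of small rank, which allows an induction on $n$, or has a nearly nondegenerate pencil of Hessians. Diagonalizing the pencil uses up the $n^2$ parameters.

We then divide the variables into a core and many blocks, all of bounded size. In a suitable limit each summand involves fewer than $d$ blocks, and the equations become triangular with respect to sets of blocks. For every set of two or more blocks the numbers of unknowns and equations must agree exactly, with nonzero Jacobian. This is the content of section 4.

The specialization to blocks is modelled on the treatment of general cubics in [Brambilla, Ottaviani 2008]. The splitting in section 4 is a variant of the induction in [Abo, Ottaviani, Peterson 2009].

**0.6 Notation.** We fix $d\ge4$. The space of linear forms is $W$, so $f\in S^dW$ is a function on $W^*$. We often call elements of $W$ points. We put $p^{[k]}=p^k/k!$, so that the derivative of $p^{[k]}$ in the direction $w$ is $wp^{[k-1]}$. Scalar coefficients in a power sum are harmless, as they can be absorbed in the linear forms. Subspaces are *independent* if their sum is direct.

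## 1. Subspaces in general position

**1.1** We use two facts throughout.

- General points of an irreducible variety spanning a vector space are independent modulo a given subspace, as long as their number does not exceed its codimension.
- For vectors depending on parameters in an irreducible variety, independence and spanning are open conditions. So we may check finitely many such conditions at different special values of the parameters. To prove spanning we may also pass to limits of linear combinations.

The next lemma is the stationarity argument of [Ådlandsvik 1988], [Nenashev 2017] and [Blomenhofer, Casarotti 2023], stated for several families.

**1.2 Lemma.** *Let $R$ be an irreducible representation of a connected algebraic group. Let $\mathcal F_1,\dots,\mathcal F_k$ be irreducible invariant families of subspaces of $R$, of dimensions $\delta_1,\dots,\delta_k$. Let $\Sigma$ be the sum of $n_j$ general members of $\mathcal F_j$, for $j=1,\dots,k$. If*
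$$\sum_j(n_j+\delta_1)\delta_j<\dim R,$$
*then a general $T\in\mathcal F_1$ meets $\Sigma$ in $0$.*

*Proof.* Let $\Sigma_i$ arise from $\Sigma$ by adding $i$ general members of each family. If $T\cap\Sigma\ne0$, then $T\cap\Sigma_i=T\cap\Sigma_{i+1}\ne0$ for some $i<\delta_1$. By symmetry, $T\cap\Sigma_i$ is then unchanged when one summand of $\Sigma_i$ is replaced by another general member of its family. So this intersection depends only on $T$. As $T$ varies, these intersections span a nonzero subrepresentation contained in $\Sigma_i\ne R$, a contradiction. $\square$

**1.3 Lemma.** *Given independent subspaces $T_1,\dots,T_k$ and a subspace $L$, one can discard at most $\dim L$ of the $T_i$ so that the others together with $L$ are independent.*

*Proof.* Go through the list, and discard $T_i$ if it meets the sum of $L$ and the spaces kept so far nontrivially. Each time this happens, $\dim L\cap(T_1+\dots+T_i)$ increases. $\square$

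## 2. Pencils of Hessians

We need a bound of Schmidt's type, cf. [Kazhdan, Lampert, Polishchuk 2021], and recall its proof.

**2.1 Lemma.** *If a form $G$ of degree $e\ge2$ is singular along an affine subvariety of codimension $c$, then $G$ is a sum of at most $(e-1)c$ products of two forms of positive degree.*

*Proof.* Near a smooth point of the subvariety $G$ lies in the square of its ideal. So $G=\sum_{i=1}^cg_ih_i$, with all $g_i,h_i$ vanishing at the point. The term of degree $e$ in the Taylor expansion of the left side is $G$ itself. Compare it with the right side. $\square$

Let $H(v)$ be the Hessian of $f$ at $v\in W^*$. It is a quadratic form on $W^*$.

**2.2 Proposition.** *There are $K'\ge4$ and $n_0$, depending only on $d$, with $M=\dim S^{d-2}\mathbf C^{K'}$ even, such that for $n\ge n_0$ every $f\in S^dW$ satisfies one of the following.*

*(a) $\operatorname{rk}f\le r_{\max}(n-1,d)+\gamma(n)-\gamma(n-1)$.*

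*(b) For general $v_1,\dots,v_{K'}\in W^*$ and a general two-dimensional subspace $\Pi\subset\mathbf C^{K'}$, the form $\sum\kappa_iH(v_i)$ has corank at most $1$ for every nonzero $\kappa\in\Pi$.*

*Proof.* We choose $h=h(d)$ below, and take for $K'$ a multiple of $2(d-2)!$ larger than $2h$. Then $M$ is even.

Suppose that (b) fails. Then the set of $(\kappa,v)$ with corank at least 2 has a component of codimension at most 1. Either this component is a hyperplane $\kappa_i=0$, or we can absorb the $\kappa_i$ in the $v_i$ by homogeneity. So for $h'=K'-1$ or $h'=K'$ the form
$$q(v)=H(v_1)+\dots+H(v_{h'})$$
has corank at least 2 along an irreducible $\mathcal D\subset(W^*)^{h'}$ of codimension at most 1. Let $v\in\mathcal D$ be generic over a countable algebraically closed field of definition $\Bbbk$. Put $N=\ker q(v)$, and write $q_\tau$ for the derivative of $q$ at $v$ in the direction $\tau$.

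*A special derivative.* Write $q$ in block form with respect to $N$ and a complement. The Schur complement, a quadratic form on $N$, vanishes on $\mathcal D$ near $v$. Hence $q_\tau|_N=0$ for $\tau\in T_v\mathcal D$, and the forms $q_\tau|_N$ for arbitrary $\tau$ are all proportional. Since $\dim N\ge2$, they have a common isotropic vector $k\ne0$.

The value of the Schur complement on $k$ is a function which vanishes on $\mathcal D$ and is critical at $v$. So its second derivative vanishes on $T_v\mathcal D$:
$$q_{\tau_1\tau_2}(k,k)=2\langle q_{\tau_1}k,q_{\tau_2}k\rangle\qquad(\tau_1,\tau_2\in T_v\mathcal D).$$
Here $\langle\,,\rangle$ is the nondegenerate form on $N^\perp\subset W$ inverse to $q(v)$.

Divide the $v_i$ into two groups of size at least $h$. If $\tau_1$ moves only the first group and $\tau_2$ only the second, the left side is zero. So the two groups give orthogonal subspaces of $N^\perp$, and one of these has dimension at most $n/2$. Say it belongs to the group containing $v_1,\dots,v_h$. Dropping the condition $\tau\in T_v\mathcal D$ adds at most one dimension.

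Put $g=\partial_kf$. If $\tau$ moves only $v_i$, in the direction $w$, then $q_\tau k=\operatorname{Hess}(g)(v_i)\,w$. Taking annihilators, we find $A\subset W^*$ with $\dim A\ge n/2-1$ such that $\partial_ag$ is singular at $v_1,\dots,v_h$ for every $a\in A$.

*The shape of $g$.* For $a\in A$, the coordinates of $v_1,\dots,v_h$ have transcendence degree at least $hn-1-2n$ over $\Bbbk(k,a)$. So the singular locus of $\partial_ag$ has codimension at most $3n/h$.

Consider the form $G(a,w)=(\partial_ag)(w)$ on $A\oplus W^*$. It vanishes, together with its $w$-derivatives, on an irreducible variety of codimension at most $3n/h$ which dominates $A$. The general tangent space of this variety maps onto $A$, so the $a$-derivatives vanish on it as well. By 2.1, $G$ is a sum of at most $3dn/h$ products.

Write $W^*=A\oplus A'$ and $g=\sum g_j$, with $g_j$ of degree $j$ on $A$. Then $G(a,ta+a')=\sum_j jt^{j-1}g_j(a+a')$. Using $d-1$ values of $t$, we see that $g-g_0$ is a sum of at most $3d^2n/h$ products. The form $g_0$ involves at most $n/2+1$ variables.

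*The rank of $g$.* Call $l\in W$ admissible if $l(k)\ne0$, and let $\operatorname{rk}'$ be the rank with respect to admissible forms. If $W'\subset W$ contains an admissible form, then every $F\in S^eW'$ has
$$\operatorname{rk}'F\le2r_{\rm gen}(\dim W',e).$$
This is the argument of Blekherman and Teitler: the sums of $r_{\rm gen}$ admissible powers contain a dense open set $\Omega$, and $\Omega$ meets $F-\Omega$.

Thus a form of degree $e$ has $\operatorname{rk}'=O(n^{e-1})$, and a monomial $l^il'^j$ has bounded $\operatorname{rk}'$. Expanding both factors, each of our products of degree $d-1$ has $\operatorname{rk}'\le cn^{d-3}$, with $c=c(d)$. By 0.2,
$$\operatorname{rk}'g\le\big(2^{3-d}+o(1)\big)\frac{n^{d-2}}{(d-1)!}+\frac{3cd^2}{h}\,n^{d-2}.$$
On the other hand $\gamma(n)-\gamma(n-1)\sim\frac{d-1}d\cdot\frac{n^{d-2}}{(d-1)!}$. Since $2^{3-d}\le\frac12<\frac{d-1}d$, we can choose $h$ and $n_0$ so that $\operatorname{rk}'g\le\gamma(n)-\gamma(n-1)$.

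Finally we integrate, as in [Białynicki-Birula, Schinzel 2008]. If $g=\sum l_i^{[d-1]}$ with admissible $l_i$, then $f-\sum l_i^{[d]}/l_i(k)$ is killed by $\partial_k$. So it is a form in $n-1$ variables, and (a) holds. $\square$

## 3. Blocks of variables and presentations of zero

**3.1** Let $K',M$ be as in 2.2. Choose a multiple $b$ of $d!$ that is large in terms of $d$. Then let $K$ be any integer that is large in terms of $d,K',b$. In sections 3 to 5 the symbols $O$, $o$ and $\sim$ refer to $K\to\infty$.

Suppose that
$$W=X\oplus Y,\qquad Y=U_1\oplus\dots\oplus U_m,\qquad\dim X=K,\quad\dim U_i=b.$$
We call $X$ the *core* and the $U_i$ the *blocks*. Let $X'\subset X$ be spanned by $K'$ of the core variables, and put $C=S^{d-2}X$ and $C'=S^{d-2}X'$.

For a set $\sigma$ of $s$ blocks put $A_\sigma=X\oplus\bigoplus_{i\in\sigma}U_i$. Let $E^e_\sigma$ be spanned by the monomials of degree $e$ which involve exactly the blocks in $\sigma$. Let $\pi_\sigma$ be the projection onto these monomials, and put $E_\sigma=E_\sigma^d$. The *multilinear part* of $E^e_\sigma$ is $S^{e-s}X\otimes\bigotimes_{i\in\sigma}U_i$. For $\sigma=\{i,j\}$ put
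$$I_\sigma=C'\otimes U_i\otimes U_j\subset E_\sigma.$$

**3.2** Let $\Delta$ be the difference operator of step $b$, and put $a_s=\Delta^s\gamma(K)$. Then $a_s\in(b^s/d!)\mathbf Z$ and $a_d=0$. By inclusion and exclusion, $\dim E_\sigma$ is the $s$-th difference of $n\gamma(n)$ at $K$. The product rule and Newton's formula give
$$\dim E_\sigma=(K+sb)a_s+sb\,a_{s-1},\qquad \gamma(K+mb)=\sum_s a_s\binom ms.\tag{3.2.1}$$
For $s\le e$, respectively $s<d$, we have
$$\dim E^e_\sigma\sim\frac{b^sK^{e-s}}{(e-s)!},\qquad a_s\sim\frac{b^sK^{d-s-1}}{d\,(d-s-1)!}.\tag{3.2.2}$$

**3.3** For the rest of this section consider a single block $U$, with basis $e_1,\dots,e_b$. Write points of $A=X\oplus U$ as $p=c_p+u_p$, and let $u_p(\chi)$ be the coordinates of $u_p$. Let $D$ be the quotient of $S^dA$ by the forms of degree at most 1 in $U$. We study the zero fibres of
$$\Sigma_a\colon A^a\to D,\qquad Z\mapsto\sum_{p\in Z}p^{[d]}.$$

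Choose $t=O(K^{d-3})$ at least as large as the dimensions of $S^dU$, of $S^{d-3}X$, and of the space of homogeneous polynomial functions of degree $d-1$ on $A$ that vanish to order two along $X$.

Then $\Sigma_t$ is a submersion at general $(p_1,\dots,p_t)$. Indeed, $D^*$ consists of the functions of degree $d$ vanishing to order two along $X$. If such a function is singular at all $p_i$, its derivatives in the directions of $X$ vanish identically. So it is a function on $U$, and hence zero.

Put $Z^0=(p_1,\dots,p_t,\zeta p_1,\dots,\zeta p_t)$, where $\zeta^d=-1$. For $a>4t$ let $\mathcal Z_a$ be the component of $\Sigma_a^{-1}(0)$ through the smooth point $(Z^0,0,\dots,0)$. It is invariant under $GL(U)$, it dominates the space of the last $a-2t$ points, and $\mathcal Z_a\times0\subset\mathcal Z_{a+1}$.

Moreover $\mathcal Z_a$ is invariant under all permutations of the points. To see this, note that the lines $(Z^0,\tau Z^0,0,\dots)$ and $(\tau Z^0,Z^0,0,\dots)$ consist of smooth points of the fibre. So $\mathcal Z_a$ is also the component through $(0,Z^0,0,\dots)$. It is therefore invariant under the permutations fixing the first $2t$ indices, and under those fixing the next $2t$. These generate the symmetric group.

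Put $z=8t+2$ and $\mathcal Z=\mathcal Z_z$. For $Z\in\mathcal Z_a$ the form $\sum p^{[d]}$ has degree at most 1 in $U$. Differentiating twice in $U$ gives the *standard relations*
$$\sum_{p\in Z}\varphi(u_p)\,c_p^{[d-2]}=0,\qquad\varphi\in S^2U^*.$$

**3.4 Lemma.** *Let $N'\subset C$ have dimension at most $M+z$. For general $Z\in\mathcal Z$, every linear relation among the $c_p^{[d-2]}$ in $C/N'$ is standard.*

*Proof.* Let $\rho(a)$ be the dimension of the space of relations for general $Z\in\mathcal Z_a$, where $4t<a\le z$. Since $\rho(4t+1)\le4t+1$, it suffices to show that $\rho(a+1)\le\rho(a)$, and that in case of equality all relations for $\mathcal Z_a$ are standard.

Take a general $Z\in\mathcal Z_a$ and put $\Lambda=N'+\langle c_p^{[d-2]}:p\in Z\rangle$. It has dimension $O(K^{d-3})$. For general $q\in A$ consider the variety of pairs $(Z',\lambda)$ with
$$\Sigma_a(Z')+\lambda q^{[d]}=0\quad\text{in }D.$$
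Near $(Z,0)$ it is smooth, $\lambda$ is a submersion on it, and $(Z',\lambda^{1/d}q)\in\mathcal Z_{a+1}$. At $(Z,0)$ the $a+1$ vectors $c_p^{[d-2]},c_q^{[d-2]}$ have $\rho(a)$ relations modulo $N'$. Hence $\rho(a+1)\le\rho(a)$.

Suppose that equality holds. Then these vectors have constant rank near $(Z,0)$, so every relation $(\mu_p)$ for $Z$ extends to a neighbourhood. Differentiating it gives
$$\sum_p\mu_p\,\dot c_p\,c_p^{[d-3]}\in\Lambda+\mathbf Cc_q^{[d-2]}\quad\text{whenever}\quad\sum_p\dot p\,p^{[d-1]}\in\mathbf Cq^{[d]}\text{ in }D.$$
If the second sum is zero, then the first lies in $\Lambda$, since $q$ can vary. So sending the second sum to the first defines a linear map $\Theta\colon D\to C/\Lambda$, and
$$\Theta(q^{[d]})=\varphi(q)\,c_q^{[d-2]}$$
for a rational function $\varphi$ on $A$.

The annihilator of $\Lambda$ in $S^{d-2}X^*$ has dimension larger than $\dim S^{d-3}X$, so its elements have no common factor. Hence $\varphi$ is a polynomial. It has degree 2 and vanishes to order two along $X$, so $\varphi\in S^2U^*$. The standard relation of $\varphi$ yields the same map $\Theta$, as one sees by differentiating the last displayed formula at $q=p$. Subtracting it, we may assume that $\Theta=0$. This means that $\mu_pXc_p^{[d-3]}\subset\Lambda$ for all $p$.

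If some $\mu_p\neq0$, then $Xc_p^{[d-3]}\subset\Lambda$ for one point of the general $Z$, and by symmetry for all its points. But the $c_p^{[d-3]}$ span $S^{d-3}X$. So $\Lambda=C$, a contradiction. $\square$

Let $\pi$ be the projection onto the monomials involving $U$, and let $L(Z)$ be the span of the $\pi(p^{[d-1]})$ for $p\in Z$.

**3.5 Corollary.** *Let $N'$ and $Z$ be as in 3.4. Then $L(Z)$ is spanned by the vectors of the last $z-b$ points. Its limit under a one-parameter subgroup of $GL(U)$ contains*
$$(e_1\otimes N_1)\oplus(e_2\otimes N_2),$$
*where $N_2\subset N_1\subset C$, $\;N_1\cap N'=0$, and $\dim N_1+\dim N_2=z-b$.*

*Proof.* Differentiating once in $U$ gives $\sum_pu_p(\chi)\pi(p^{[d-1]})=0$ for all $\chi$. The first $b$ vectors $u_p$ form a basis of $U$, and the first assertion follows.

Give $e_1$ weight 2, $e_2$ weight 3, and the other $e_\chi$ weight 4. The lowest weight terms of elements of $L(Z)$ include $e_1\otimes N_1$ and $e_2\otimes N_2$, where $N_1=\langle c_p^{[d-2]}\rangle$ and
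$$N_2=\Big\{\sum\mu_pu_p(2)c_p^{[d-2]}\ :\ \sum\mu_pu_p(1)c_p^{[d-2]}=0\Big\}.$$
By 3.4, $N_1\cap N'=0$ and $\dim N_1=z-\binom{b+1}2$. Also the coefficients in the definition of $N_2$ are $\mu_p=\varphi(u_p)/u_p(1)$, with $\varphi\in S^2U^*$. No nonzero cubic vanishes at all $u_p$. So by 3.4 again, the element of $N_2$ given by $\varphi$ is zero exactly if $u(1)$ divides $\varphi$. Thus $\dim N_2=\binom{b+1}2-b$. $\square$

## 4. Tangent spaces for several blocks

**4.0** Let $\sigma=\{1,\dots,s\}$ with $2\le s\le d$. To points $p\in A_\sigma$ and $q\in A_{\sigma\setminus j}$ we attach the subspaces
$$T_p=\pi_\sigma\big(A_\sigma\,p^{[d-1]}\big),\qquad L_q=U_j\otimes\pi_{\sigma\setminus j}\big(q^{[d-1]}\big)$$
of $E_\sigma$. We call $L_q$ a *ruling in direction $j$*. Put
$$\alpha=a_{s-1}\ \text{ for }s\ge3,\qquad\alpha=a_1-Mb/2-(z-b)\ \text{ for }s=2.$$
In both cases $\alpha\sim a_{s-1}$.

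We record a spanning property for $s<d$. The non-multilinear monomials of $E_\sigma$ that are linear in $U_j$ span the tensor product of $U_j$ with a space of dimension $O(K^{d-s-1})=o(\alpha)$. The monomials of degree at least 2 in every block span a space of dimension $O(K^{d-2s})=o(a_s)$. Hence 1.1 gives:

$(*)$ *Modulo the multilinear part, any fixed positive fraction of $\alpha$ general rulings in direction $j$ spans all monomials linear in $U_j$. Modulo the monomials linear in some block, $E_\sigma$ is spanned by the $\pi_\sigma(p^{[d]})$ for any fixed positive fraction of $a_s$ general points.*

For $s=d$ all of $E_\sigma$ is multilinear, and $(*)$ is trivial.

**4.1 Proposition.** *Take $a_s$ general points $p\in A_\sigma$, and for each $j\in\sigma$ take $\alpha$ general points $q\in A_{\sigma\setminus j}$.*

*(a) If $s\ge3$, then $E_\sigma=\bigoplus T_p\oplus\bigoplus L_q$.*

*(b) If $s=2$, add to the points $q$ of each block the last $z-b$ points of a general member of $\mathcal Z$ for that block. Then $E_\sigma=I_\sigma\oplus\bigoplus T_p\oplus\bigoplus L_q$.*

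*In both cases $\dim T_p=K+sb$ and $\dim L_q=b$.*

By (3.2.1) the stated dimensions add up to $\dim E_\sigma$, so it suffices to prove spanning. We split along the basis $e_1,\dots,e_b$ of $U_1$. The $\alpha$ general rulings in direction 1 are kept until the end, when each of them contributes one general vector to each of the $b$ pieces.

**4.2 Specialization.** Put $B=E^{d-1}_{\sigma\setminus1}$. Then $U_1\otimes B$ is the part of $E_\sigma$ linear in $U_1$, and $\alpha\sim\frac1d\dim B$.

For $s=2$ apply 3.5 to block 2, with basis $e'_1,\dots,e'_b$ and with $N'=C'$. This gives subspaces $N_2'\subset N_1'$. Then apply it to block 1 with $N'=C'\oplus N_1'$, which gives $N_2\subset N_1$. Put $N_\chi=0$ for $\chi\ge3$. In the limit, $I_\sigma$ and the rulings coming from $\mathcal Z$ give the subspace $\bigoplus_\chi e_\chi\otimes F_\chi$, where
$$F_\chi=\big((C'\oplus N_\chi)\otimes U_2\big)\oplus(N_1'\otimes e_1')\oplus(N_2'\otimes e_2')\subset B.$$
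This subspace has the full dimension $Mb^2+2b(z-b)$, and $\dim F_\chi\equiv z\pmod b$ for all $\chi$. For $s\ge3$ put $F_\chi=0$.

Write $p=\bar p+u$ with $u\in U_1$ and $\bar p\in A_{\sigma\setminus1}$. We suppress $\pi_{\sigma\setminus1}$ in second tensor factors. Then $T_p$ consists of the vectors
$$\sum_{k\ge1}\Big(wu^{[k-1]}\otimes\bar p^{[d-k]}+u^{[k]}\otimes\bar w\,\bar p^{[d-k-1]}\Big),\qquad w\in U_1,\ \bar w\in A_{\sigma\setminus1}.\tag{4.2.1}$$
Put $\bar T_p=A_{\sigma\setminus1}\bar p^{[d-2]}\subset B$.

To *specialize $p$ with colour $\chi$* means to put $u=\tau e_\chi$ and let $\tau\to0$. The limit of $T_p$ then contains
$$e_\chi\otimes\bar T_p,\qquad e_{\chi'}\otimes\bar p^{[d-1]}\ \ (\chi'\ne\chi),\qquad e_\chi^2\otimes\bar p^{[d-2]}.\tag{4.2.2}$$
The last vector comes from $w=u$ and $\bar w=-\bar p/(d-1)$. Altogether these are $K+sb$ generators. In the same way a ruling $L_q$ in a direction $j\ge2$ specializes to $e_\chi\otimes\bar L_q$, where
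$$\bar L_q=U_j\otimes\pi_{\sigma\setminus\{1,j\}}\big(\bar q^{[d-2]}\big)\subset B.$$

We shall give a colour to each point $p$ and to each of the general rulings in directions $j\ge2$. Everything of colour $\chi<b$ is specialized. Of colour $b$ we specialize only $\nu'<b$ points. The other points and rulings of colour $b$ stay general, and we call them *free*.

Let $B_\chi\subset B$ be the sum of

- the space $F_\chi$,
- all $\bar T_p$ and $\bar L_q$ of colour $\chi$,
- the lines $\mathbf C\bar p^{[d-1]}$ for the specialized points of the other colours.

Let $\beta_\chi$ be its expected dimension, counting $K+(s-1)b$ for each $\bar T_p$ and $b$ for each $\bar L_q$.

**4.3 The choice of colours.** We arrange that
$$\beta_\chi=\dim B-\alpha\ \text{ for }\chi<b,\qquad\beta_b\sim\tfrac{d-1}d\dim B.\tag{4.3.1}$$

Let $s\ge3$. Take $\nu'=0$, and give each colour $a_s/b$ points and $a_{s-1}/b$ rulings in each direction $j\ge2$. For $\chi<b$ this gives
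$$\beta_\chi=\frac{a_s}b(K+sb-2)+(s-1)a_{s-1}.$$
If $s=d$, then (4.3.1) already holds. If $s<d$, then by (3.2.2) all $\beta_\chi$ and $\dim B-\alpha$ are asymptotic to $\frac{d-1}d\dim B$. The numbers $a_s/b$, $a_{s-1}$ and $\dim B$ lie in $(b^{s-1}/d!)\mathbf Z\subset b\mathbf Z$. So we obtain (4.3.1) by moving $o(\alpha)$ rulings to or from colour $b$.

Let $s=2$, and let $\nu$ be the largest multiple of $b$ not exceeding $a_2/(b-2)$. Give no points to colours 1 and 2, give $\nu$ points to each of the colours $3,\dots,b-1$, and give the rest to colour $b$. Then $\beta_\chi\equiv z+\nu'\pmod b$ for all $\chi<b$. Choose $\nu'$ so that this is congruent to $\dim B-\alpha$.

The equalities in (4.3.1) now determine the number $\ell_\chi$ of rulings of colour $\chi<b$. The remaining $\ell_b$ rulings get colour $b$. By (3.2.2),
$$\frac{\ell_\chi}{\dim C}\to\frac{d-1}d\quad(\chi=1,2),\qquad\frac{\ell_\chi}{\dim C}\to\frac{b-2d+2}{d(b-2)}\quad(3\le\chi\le b).$$
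So all $\ell_\chi$ are positive, and (4.3.1) holds.

In both cases the number of points of one colour is at most $(1+o(1))\,a_s/(b-2)$. For $s<d$ this is less than $\dim E^{d-2}_{\sigma\setminus1}\sim d\,a_s/b$.

**4.4 Lemma.** *$\dim B_\chi=\beta_\chi$ for every $\chi$.*

*Proof.* By 1.1 we may treat each $\chi$ separately, and omit the lines $\mathbf C\bar p^{[d-1]}$. Project to the multilinear part
$$R=S^{d-s}X\otimes U_2\otimes\dots\otimes U_s$$
of $B$. It is an irreducible representation of $GL(X)\times\prod_{j\ge2}GL(U_j)$. For $\bar p=c+u_2+\dots+u_s$, the image of $\bar T_p$ is the tangent space to the Segre–Veronese cone at $c^{[d-s]}u_2\cdots u_s$, which has dimension $K+O(1)$. The image of $\bar L_q$ has dimension $b$. We first show that these images and $F_\chi$ are independent.

*Case $3\le s\le d-2$.* The dimensions add up to $(\frac{d-1}d+o(1))\dim R$. The additional terms in 1.2 amount to at most $(1+o(1))K^2$, and $K^2\le2b^{-2}\dim R$. So 1.2 applies to each space in turn.

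*Case $s=d$.* There are only rulings, of total dimension $\frac{d-1}db^{d-1}$. Lemma 1.2 applies because $(d-1)b^2<b^{d-1}/d$.

*Case $s=d-1$.* Here $R=X\otimes R'$ with $\dim R'=b^{d-2}$, and there are $b^{d-2}/d$ points $c_i\otimes r_i$. Their tangent spaces are $X\otimes r_i+c_i\otimes T_i$, where $T_i$ is tangent to the Segre cone at $r_i$. The $c_i$ are independent. By 1.1, the $r_j$ with $j\ne i$ are independent modulo $T_i$. Reducing modulo $X\otimes\langle r_j\rangle_j$ now shows that the tangent spaces are independent. The rulings can then be added by 1.2 with $\delta_1=b$, since the additional terms are $(b+o(1))K<\frac1d\dim R$.

*Case $s=2$.* The rulings are $c^{[d-2]}\otimes U_2$ with general $c\in X$. For $\chi=1,2$ there are no tangent spaces, and 1.1 suffices.

For $\chi\ge3$ choose all $u_2$ in $U'=\langle e_3',\dots,e'_b\rangle$. Then all our spaces split along
$$R=(C\otimes e_1')\oplus(C\otimes e_2')\oplus(C\otimes U').$$
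In the first two summands we find $C'\oplus N_i'$ and general vectors $c^{[d-2]}$. These are independent by 1.1.

In the third summand we find $C'\otimes U'$, general tangent spaces and general rulings. As $K\to\infty$, the sum of their dimensions divided by $\dim(C\otimes U')$ tends to
$$\frac{(d-2)b^2}{d(b-2)^2}+\frac{b-2d+2}{d(b-2)}.$$
For large $b$ this is close to $\frac{d-1}d$. The additional terms in 1.2 contribute at most $\frac2{b-2}+o(1)$ to the ratio. So the tangent spaces and rulings are independent, even with $Mb$ more of each kind. By 1.3, the required numbers of them are independent together with $C'\otimes U'$.

This proves independence in $R$, and settles the case $s=d$. For $s<d$ consider a relation in $B$. By what we have shown, it involves only vectors $\bar w\bar p^{[d-2]}$ with
$$\bar w=\tau_0c+\sum_{j\ge2}\tau_ju_j,\qquad(d-s)\tau_0+\sum_{j\ge2}\tau_j=0.$$
The component of such a vector that is quadratic in $U_j$ and linear in the other blocks is
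$$(\tau_j-\tau_0)\,c^{[d-s-1]}u_2\cdots u_j^{[2]}\cdots u_s.$$
These products span a space of dimension asymptotic to $\frac{b+1}2\dim E^{d-2}_{\sigma\setminus1}$. So they are independent for the points of one colour. Hence $\tau_j=\tau_0$ for all $j$, and $\bar w=0$. $\square$

**4.5** *End of the proof of* (4.1). Let $\Lambda\subset E_\sigma$ be the sum of the $e_\chi\otimes F_\chi$, the spaces (4.2.2), the specialized rulings, and the free spaces. It comes with $\dim E_\sigma-b\alpha$ generators.

Put $G=\bigoplus_{\chi<b}e_\chi\otimes B$. Of our generators, $(b-1)(\dim B-\alpha)$ span $\bigoplus_{\chi<b}e_\chi\otimes B_\chi\subset G$. We claim that the other $\dim(E_\sigma/G)-\alpha$ are independent modulo $G$.

Project a relation to $e_b\otimes B$. By 4.4, it can involve only the vectors $e_\chi^2\otimes\bar p^{[d-2]}$ of specialized points, and vectors (4.2.1) of free points with
$$\bar w=-\frac{w(b)}{(d-1)u(b)}\,\bar p.$$
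The part of such a vector that is quadratic in $U_1$ is
$$uw'\otimes\bar p^{[d-2]},\qquad w'=w-\frac{d-2}{2(d-1)}\,\frac{w(b)}{u(b)}\,u,$$
and the map $w\mapsto w'$ is invertible.

By 4.3 the vectors $\bar p^{[d-2]}$ of any one colour are independent. Look first at the monomials of $S^2U_1$ divisible by $e_b$. Only colour $b$ contributes to them, and $uw'$ contains such a monomial unless $w'=0$. So the terms of colour $b$ vanish. Then the terms $e_\chi^2\otimes\bar p^{[d-2]}$ of the other colours vanish too. This proves the claim.

Thus $E_\sigma/(\Lambda+G)$ has dimension $\alpha$. By $(*)$, applied to the free rulings and points, it is a quotient of $e_b\otimes B$.

Now add the $\alpha$ general rulings in direction 1. Their sum is $U_1\otimes P$, where $P\subset B$ is spanned by $\alpha$ general points of an irreducible variety spanning $B$. By 1.1 and (4.3.1), $P+B_\chi=B$ for $\chi<b$. Hence $\Lambda+U_1\otimes P$ contains $G$. By 1.1 again, $e_b\otimes P$ spans $E_\sigma/(\Lambda+G)$. $\square$

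## 5. A triangular system of equations

**5.1** For each set $\tau$ of blocks take a list $Z_\tau$ of points of $A_\tau$, with
$$|Z_\emptyset|=t_0,\qquad|Z_{\{i\}}|=a_1-Mb/2+b,\qquad|Z_\tau|=a_{|\tau|}\ \text{ for }|\tau|\ge2.$$
Here $t_0=\dim S^d\mathbf C^{K+db}$, which does not depend on $m$. The lists are empty for $|\tau|\ge d$. Each $p\in Z_\tau$ carries a weight $\lambda_p\in\mathbf C$ and a displacement $\xi_p=\sum_{j\notin\tau}\xi_{p,j}$, with $\xi_{p,j}\in U_j$. Put
$$G_\varepsilon=\sum_\tau\sum_{p\in Z_\tau}\varepsilon^{|\tau|}\lambda_p\,(p+\varepsilon\xi_p)^{[d]}.$$

The terms belonging to $\tau$ contribute to $\pi_\sigma(G_\varepsilon)$ in order at least $|\tau|+|\sigma\setminus\tau|$. So $\pi_\sigma(G_\varepsilon)$ is divisible by $\varepsilon^{|\sigma|}$, and the coefficient of this power is
$$\Phi_\sigma=\sum_{\tau\subset\sigma}\ \sum_{p\in Z_\tau}\lambda_p\,\pi_\tau\big(p^{[d-|\sigma\setminus\tau|]}\big)\prod_{j\in\sigma\setminus\tau}\xi_{p,j}.\tag{5.1.1}$$

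We view $\Phi_\sigma$ in the following quotient $\bar E_\sigma$ of $E_\sigma$. For $\sigma=\{i\}$ it is the space $D_i$ of 3.3 for the block $U_i$. For $|\sigma|=2$ it is $E_\sigma/I_\sigma$. For $|\sigma|\ge3$ it is $E_\sigma$.

**5.2 Proposition.** *For all sufficiently small $r_i\in D_i$, the system*
$$\Phi_{\{i\}}=r_i\quad(1\le i\le m),\qquad\Phi_\sigma=0\quad(2\le|\sigma|\le d)$$
*has a solution at which $(\Phi_\sigma)_{\sigma\neq\emptyset}$ is a submersion to $\bigoplus\bar E_\sigma$.*

*Proof.* The *unknowns at $\sigma$* are the points and weights of $Z_\sigma$, and the $\xi_{q,j}$ with $j\in\sigma$ and $q\in Z_{\sigma\setminus j}$. By (5.1.1), $\Phi_\sigma$ involves only unknowns at subsets of $\sigma$. So it suffices to solve the equations in order of size, with each $\Phi_\sigma$ submersive in the unknowns at $\sigma$.

*Single blocks.* Let $Z_{\{i\}}$ consist of a general member of $\mathcal Z$ and $\alpha$ general points, as in 4.1(b), all of weight 1. Put $\xi_p=0$ for the first $b$ points, and no longer count these displacements as unknowns. Then $\Phi_{\{i\}}=\sum p^{[d]}$ is submersive in the first $z$ points. Moreover 4.1(b) and $(*)$ hold for all pairs of blocks, with general $Z_{\{i,j\}}$.

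These conditions are open, and they are not affected by scaling the $\alpha$ general points. Make those points small. Then a small motion of the first $z$ points solves $\Phi_{\{i\}}=r_i$ for any small $r_i$. Fix this solution, and a countable field $\Bbbk$ over which it is defined.

*The empty set.* Give the points of $Z_\emptyset$ weight $-1$. Choose them and their displacements generically over $\Bbbk$. They do not contribute to the $D_i$. For $|\sigma|\ge2$ they contribute an element $-P_\sigma$ of the multilinear part of $\bar E_\sigma$.

For any fixed $\sigma$ with $|\sigma|\le d$, the coordinates of all $P_\tau$ with $\tau\subset\sigma$ and $|\tau|\ge2$ are algebraically independent over $\Bbbk$. Indeed, this tuple is a sum of $t_0$ generic points of an irreducible cone, namely a projection of the Veronese cone. That cone spans the ambient space, whose dimension is at most $t_0$.

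*Two or more blocks.* Normalize the first coordinate of each point of $Z_\sigma$ to be 1. There are then exactly $\dim\bar E_\sigma$ unknowns at $\sigma$. Let $\Bbbk_\sigma$ be the algebraic closure of $\Bbbk(P_\tau:\tau\subsetneq\sigma,\ |\tau|\ge2)$. By induction we find a solution in which

1. the unknowns at $\sigma$ are algebraic over $\Bbbk_\sigma(P_\sigma)$, and the weights are nonzero;
2. the points of $Z_\sigma$ are generic over $\Bbbk_\sigma$.

Suppose this is done for the proper subsets of $\sigma$. If $|\sigma|\ge3$, the lists $Z_{\sigma\setminus j}$ are jointly generic over $\Bbbk$. This follows from 1 and 2, since each $P_{\sigma\setminus j}$ is algebraically independent of all other $P_\tau$ with $\tau\subset\sigma$. So for every $|\sigma|\ge2$, the statements 4.1 and $(*)$ hold with our lists $Z_{\sigma\setminus j}$ and general $Z_\sigma$.

Consider $\varphi=\Phi_\sigma+P_\sigma$ as a map in the unknowns at $\sigma$. It is defined over $\Bbbk_\sigma$. When the weights are nonzero, the image of its differential is the sum of the $T_p$ and $L_q$. So by 4.1, $\varphi$ is étale when the points are general and the weights are nonzero.

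For fixed points, $\varphi$ is affine linear in the weights and displacements. By $(*)$, this affine map is surjective modulo the multilinear part, even if any one weight is prescribed. Hence, over an open set of positions, the preimage $\mathcal Y$ of the multilinear part is an affine bundle on which no weight vanishes identically.

So $\mathcal Y$ is irreducible, and $\varphi$ maps it dominantly and generically finitely to the multilinear part. The point $P_\sigma$ is generic there over $\Bbbk_\sigma$. It therefore has a preimage which is a generic point of $\mathcal Y$. This preimage solves $\Phi_\sigma=0$ and satisfies 1 and 2, and $\varphi$ is étale at it. $\square$

## 6. Proof of the main result

**6.0** Call a number *bounded* if it has a bound depending only on $d$. We show that a form $f$ satisfying 2.2(b) has rank at most $\gamma(n)$ plus a bounded number, for $n$ large.

Choose a bounded $K$, large enough for sections 3 to 5, with $K\equiv n\pmod b$. Write $n=K+mb$. Extend $v_1,\dots,v_{K'}$ to a basis of $W^*$. Let $X'$ be spanned by the first $K'$ vectors of the dual basis, $X$ by the first $K$, and $Y$ by the rest.

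Let $J\subset S^dW$ be the space of forms of degree at most 1 in $Y$. An element of $J$ depends on at most $K+\dim S^{d-1}X$ linear forms, so it has bounded rank. We may therefore work modulo $J$. We may also add a bounded number of powers to $f$.

**6.1 The pencil.** For $F\in S^dW$ let $Q(F)$ be its component in $C'\otimes S^2Y$. A basis $\kappa,\kappa'$ of $\Pi$ defines two functionals
$$\psi_1=\sum\kappa_i\partial_{v_i}^{d-2},\qquad\psi_2=\sum\kappa_i'\partial_{v_i}^{d-2}$$
on $C'$. The equations $\psi_1(c^{[d-2]})=\psi_2(c^{[d-2]})=0$ are two general diagonal equations in $K'\ge4$ variables. So they define the cone $\Gamma\subset X'$ over a smooth irreducible complete intersection. Since they generate its ideal, the vectors $c^{[d-2]}$ with $c\in\Gamma$ span
$$C''=\ker\psi_1\cap\ker\psi_2,\qquad\dim C''=M-2.$$

Put $q_i=\psi_i(Q(f))\in S^2Y$. Up to a constant, the pencil spanned by $q_1,q_2$ is the pencil of 2.2(b) restricted to a subspace of codimension $K$. So all its members have corank at most $K+1$.

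Adding $(c+l)^{[d]}$ to $f$, with $l\in Y$ and suitable $c\in X'$, adds any multiple of $l^2$ to one of $q_1,q_2$ and leaves the other unchanged. Add $K+1$ general squares to $q_1$. Then $q_1$ is nondegenerate, and all coranks are at most $2K+2$. Next, for general $l_j\in Y$, consider the polynomial
$$\det\Big(q_2-\theta q_1+\sum_{j=1}^{2K+2}\tau_jl_j^2\Big)$$
in $\theta$ and the $\tau_j$. By the bound on coranks, it has no nonconstant factor depending on $\theta$ alone. It has degree at most 1 in each $\tau_j$, so it is squarefree. For general $\tau_j$ its roots in $\theta$ are therefore simple.

Thus, after adding a bounded number of powers to $f$, we may assume that
$$q_1=\sum_jy_j^2,\qquad q_2=\sum_j\theta_jy_j^2$$
for a basis $y_1,\dots,y_{mb}$ of $Y$ and distinct numbers $\theta_j$. We group this basis into the blocks $U_1,\dots,U_m$.

**6.2 The other quadrics.** For each $j$ choose $M/2-1$ general points $c_{jt}\in\Gamma$. For $j\ne k$, the vectors $c_{jt}^{[d-2]}$ and $c_{kt}^{[d-2]}$ together form a basis of $C''$. For $g\in GL(Y)$ and $\eta_{jt}\in\langle y_k:k\ne j\rangle$ put
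$$F(g,\eta)=\delta\,gf+\sum_{j,t}(c_{jt}+y_j+\eta_{jt})^{[d]},$$
where $g$ acts trivially on $X$ and $\delta\neq0$ is small. Then
$$Q(F(g,\eta))=\delta\,gQ(f)+\sum_{j,t}c_{jt}^{[d-2]}\otimes(y_j+\eta_{jt})^{[2]}.$$
We want the coefficients of all $y_jy_k$ with $j\ne k$ to vanish. These coefficients lie in $C'$.

Their images in $C'/C''$ do not depend on $\eta$, and they vanish at $g=1$. Their derivatives at $g=1$ are
$$2\delta(\dot g_{jk}+\dot g_{kj}),\qquad2\delta(\theta_j\dot g_{jk}+\theta_k\dot g_{kj}).$$
So these images are submersive in $g$.

For $g=1$ the coefficients lie in $C''$. They vanish at $\delta=0$, $\eta=0$, and their derivative with respect to $\eta$ is bijective there, by the choice of the $c_{jt}$. So for small $\delta\ne0$ we can solve for $\eta$.

We obtain a point $(1,\eta^0)$ at which $Q(F)$ is diagonal and the off-diagonal coefficients of $Q(F)$ are jointly submersive. Let $r_i\in C'\otimes S^2U_i\subset D_i$ be the diagonal blocks of $Q(F(1,\eta^0))$. After multiplying the whole family $F$ by a small nonzero constant, we may assume that 5.2 applies to these $r_i$.

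**6.3 The deformation.** Let $F^\varepsilon$ arise from $F$ by dividing the variables of $X'$ by $\varepsilon^d$ and multiplying the result by $\varepsilon^{d(d-2)}$. A monomial outside $J$ has degree at most $d-2$ in $X'$, with equality exactly in $C'\otimes S^2Y$. So modulo $J$ the form $F^\varepsilon$ is polynomial in $\varepsilon$, and
$$F^\varepsilon\equiv Q(F)+O(\varepsilon^d).$$
Consider the equation
$$G_\varepsilon\equiv\varepsilon\,F(g,\eta)^\varepsilon\pmod J,\tag{6.3.1}$$
whose unknowns are $g$, $\eta$ and the data of 5.1. Sorting monomials gives
$$S^dW/J=\bigoplus_{|\sigma|=2}I_\sigma\ \oplus\ \bigoplus_iD_i\ \oplus\ \bigoplus_{|\sigma|\ge2}\bar E_\sigma.$$
Divide the components of (6.3.1) in $I_\sigma$ and $D_i$ by $\varepsilon$, and those in $\bar E_\sigma$ by $\varepsilon^{|\sigma|}$. The resulting equations are polynomial in $\varepsilon$. At $\varepsilon=0$ they read
$$Q(F)_\sigma=0\ \ (|\sigma|=2),\qquad\Phi_{\{i\}}=Q(F)_i,\qquad\Phi_\sigma=0\ \ (|\sigma|\ge2),$$
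where the subscripts on $Q(F)$ denote its components in $I_\sigma$ and $D_i$.

The first group involves only $(g,\eta)$, and by 6.2 it has the submersive solution $(1,\eta^0)$. The other two groups then have a submersive solution by 5.2. So the Jacobian of the whole system is surjective. By the implicit function theorem, (6.3.1) has a solution for small $\varepsilon\ne0$, with $g$ invertible.

**6.4** *Proof of* (0.4). By (6.3.1), a nonzero multiple of an invertible linear transform of $f$ is, modulo $J$, a sum of
$$t_0+m\Big(a_1-\frac{Mb}2+b\Big)+\sum_{s\ge2}a_s\binom ms+mb\Big(\frac M2-1\Big)$$
powers. The last term counts the powers in $F(g,\eta)$. By (3.2.1) the total equals
$$t_0+\sum_{s\ge1}a_s\binom ms=\gamma(n)-\gamma(K)+t_0.$$

Add the bounded contributions from 6.0 and 6.1. We obtain constants $c$ and $n_1\ge n_0$, depending only on $d$, such that $\operatorname{rk}f\le\gamma(n)+c$ whenever $n\ge n_1$ and $f$ satisfies 2.2(b). All other forms satisfy 2.2(a). Hence
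$$r_{\max}(n,d)-\gamma(n)\le\max\big\{c,\ r_{\max}(n-1,d)-\gamma(n-1)\big\}\qquad(n\ge n_1),$$
and the theorem follows by induction on $n$. $\square$

## References

[Abo, Ottaviani, Peterson] *Abo, H., Ottaviani, G., Peterson, C.:* Induction for secant varieties of Segre varieties, Trans. Amer. Math. Soc. **361** (2009), 767–792

[Ådlandsvik] *Ådlandsvik, B.:* Varieties with an extremal number of degenerate higher secant varieties, J. Reine Angew. Math. **392** (1988), 16–26

[Alexander, Hirschowitz] *Alexander, J., Hirschowitz, A.:* Polynomial interpolation in several variables, J. Algebraic Geom. **4** (1995), 201–222

[Ballico, De Paris] *Ballico, E., De Paris, A.:* Generic power sum decompositions and bounds for the Waring rank, arXiv:1312.3494 (2013)

[Białynicki-Birula, Schinzel] *Białynicki-Birula, A., Schinzel, A.:* Representations of multivariate polynomials by sums of univariate polynomials in linear forms, Colloq. Math. **112** (2008), 201–233

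[Blekherman, Teitler] *Blekherman, G., Teitler, Z.:* On maximum, typical and generic ranks, Math. Ann. **362** (2015), 1021–1031

[Blomenhofer, Casarotti] *Taveira Blomenhofer, A., Casarotti, A.:* Nondefectivity of invariant secant varieties, arXiv:2312.12335 (2023)

[Brambilla, Ottaviani] *Brambilla, M. C., Ottaviani, G.:* On the Alexander–Hirschowitz theorem, J. Pure Appl. Algebra **212** (2008), 1229–1251

[Brosch, Shapiro] *Brosch, D., Shapiro, B.:* A uniform bound for sums of powers of complex forms, arXiv:2612.09441 (2026)

[Buczyński, Han, Mella, Teitler] *Buczyński, J., Han, K., Mella, M., Teitler, Z.:* On the locus of points of high rank, Eur. J. Math. **4** (2018), 113–136

[Buczyński, Michałek] *Buczyński, J., Michałek, M.:* The asymptotics of maximal rank of three-way tensors, arXiv:2611.34052 (2026)

[Buczyński, Teitler] *Buczyński, J., Teitler, Z.:* Some examples of forms of high rank, arXiv:1503.08253 (2015)

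[Jelisiejew] *Jelisiejew, J.:* An upper bound for the Waring rank of a form, Arch. Math. **102** (2014), 329–336

[Kazhdan, Lampert, Polishchuk] *Kazhdan, D., Lampert, A., Polishchuk, A.:* Schmidt rank and singularities, arXiv:2104.10198 (2021)

[Nenashev] *Nenashev, G.:* A note on Fröberg's conjecture for forms of equal degrees, C. R. Math. Acad. Sci. Paris **355** (2017), 272–276

[Ranestad, Schreyer] *Ranestad, K., Schreyer, F.-O.:* Varieties of sums of powers, J. Reine Angew. Math. **525** (2000), 147–181
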